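\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Power-law growth for Hartree equations on $S^1$]{Power-law growth of high Sobolev norms of solutions to Hartree equations on $S^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the polynomial bounds on high Sobolev norms for the Hartree equation on the circle cannot be replaced by subpolynomial ones. Let $s$ be sufficiently large and let $r$ be any nonnegative integer. Arbitrarily near any even interaction potential in $C^r$ we find another one, together with small initial data in $H^s$, for which $\|u(t)\|_{H^s}>t^c$ at all large times. With smooth potentials we exceed every prescribed subpolynomial rate, and with entire potentials we still obtain $\|u(t)\|_{H^s}\to\infty$. The solutions approach a nested sequence of invariant subspaces. At each stage, one exponentially decaying Fourier mode drives a long chain of six-wave resonances.
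\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Setup of the Problem.}

We study the Hartree equation
\begin{equation}\label{H}
\begin{cases}
iu_t+\Delta u=(V*|u|^2)u,\quad x\in S^1,\ t\in\mathbb R,\\
u(x,0)=\Phi(x)\in H^s(S^1),
\end{cases}
\end{equation}
where the interaction potential $V$ is real and even. Conservation of mass and energy controls the $H^1$ norm. For $s>1$, the $H^s$ norm measures how far the solution has moved towards high frequencies. For nonnegative $V\in L^1$, Sohinger \cite[Theorem 1.2]{So} proved that, for every $\varepsilon>0$,
\begin{equation}\label{upper}
\|u(t)\|_{H^s}\le C(1+|t|)^{\frac s2+\varepsilon}\|\Phi\|_{H^s},
\end{equation}
where $C$ depends on $\Phi$ only through its mass and energy.

This leaves two questions. Does \eqref{H} have any unbounded orbit? Can the power in \eqref{upper} be replaced by $\varepsilon$? For the NLS on tori these are problems of Bourgain \cite{B00}, who conjectured that the growth is always subpolynomial. Equation \eqref{H} is a natural candidate for such a bound. Its four-wave resonances are trivial, and $V*|u|^2$ is as smooth in $x$ as $V$, uniformly in time. Moreover, the linear equation with a potential that is uniformly smooth in $x$ and $t$ does obey $t^\varepsilon$ bounds \cite{B99}. We show that the answers for \eqref{H} are nevertheless yes and no, respectively.

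\subsection{Statement of the Main Results.}

By a \emph{potential} we mean a real, even, bounded function on $S^1$. There is an absolute constant $s_0$ for which the following statements hold.

\begin{theorem}\label{T1}
Let $s\ge s_0$ and let $r\ge0$ be an integer. There exists $c=c(s,r)>0$ with the following property. Given a potential $V_0\in C^r$ and $\delta>0$, there are a potential $V\in C^r$ and $\Phi\in H^s$, with $\|V-V_0\|_{C^r}<\delta$ and $\|\Phi\|_{H^s}<\delta$, such that the solution of \eqref{H} satisfies
\[
\|u(t)\|_{H^s}>t^c\quad\text{for all sufficiently large }t.
\]
If $V_0\ge0$, one can take $V>0$.
\end{theorem}

In particular, the growth occurs in the class of equations covered by \eqref{upper}. Taking $V_0$ constant, we see that it occurs arbitrarily close to the free equation. For more regular potentials we prove:

\begin{theorem}\label{T2}
Let $s\ge s_0$ and $\delta>0$.
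\begin{enumerate}
\item[(i)] Let $G>0$ satisfy $G(t)=O(t^\varepsilon)$ as $t\to\infty$, for every $\varepsilon>0$. Every $C^\infty$ neighborhood of a smooth potential contains a potential $V$ for which \eqref{H} has a solution with $\|\Phi\|_{H^s}<\delta$ and $\|u(t)\|_{H^s}>G(t)$ for all large $t$.
\item[(ii)] Let the potential $V_0$ be a trigonometric polynomial. There is an entire potential $V$, with $|V-V_0|<\delta$ on the strip $|\operatorname{Im}x|\le1/\delta$, for which \eqref{H} has a solution with $\|\Phi\|_{H^s}<\delta$ and
\[
\lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty.
\]
Moreover, $\|u(t)\|_{H^s}\ge(\log t)^{1/123}$ along a sequence $t\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C1}
Let $s,r,c$ be as in Theorem \ref{T1}. A residual set of potentials in $C^r$ has the following property: for every $\delta>0$ there are $\Phi$ and $t>1/\delta$ with $\|\Phi\|_{H^s}<\delta$ and $\|u(t)\|_{H^s}>t^c$. The same holds for a residual set of potentials in $C^\infty$, with $\log t$ in place of $t^c$.
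\end{corollary}

We have not optimized $s_0$ or $c$. The data lie in $H^s$ and are not claimed to be smooth. We do not treat $1<s<s_0$, and we do not decide whether power-law growth is possible when $V\in C^\infty$. Our results concern the Hartree analogue of Bourgain's conjecture, and say nothing about local power nonlinearities.

\subsection{Previously known results.}

Polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}. For the NLS on the circle, better exponents were obtained in \cite{B04,So,CKO,BPTV} by normal forms and modified energies. The difficulty of transferring the linear result of \cite{B99} to nonlinear equations is discussed in \cite[Section 1.3]{So}.

In the other direction, Bourgain \cite{B96} constructed growing solutions of wave equations with a modified Laplacian or a specially designed nonlinearity. Arbitrarily large finite growth for the cubic NLS on $\mathbb T^2$ was proved in \cite{CKSTT}, and with a polynomial time estimate in \cite{GK}. Unbounded orbits are known for modified cubic nonlinearities on $\mathbb T^2$ \cite{Ha}, for the cubic NLS on $\mathbb R\times\mathbb T^2$ \cite{HPTV}, and for the Szeg\H o and half-wave equations on the circle \cite{GG,Ch2}.

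The closest result is the recent theorem of Chen \cite{Ch}. For every $s>1$, he constructs solutions of the cubic NLS on $\mathbb T^2$ whose $H^s$ norm tends to infinity. For $s>2$ he obtains the subpolynomial rate $\log\|u(t)\|_{H^s}\sim(\log t/\log\log t)^{1/2}$. These constructions for the NLS rely on the resonant rectangles of $\Z^2$, which have no counterpart on $\Z$.

For Hartree equations on $\mathbb T^2$, exchanges of energy among finitely many modes were found in \cite{GGMP}. Finite resonant exchanges on the circle appear in \cite{GT,Gi}, for other nonlinearities. We know of no earlier unbounded orbit for \eqref{H}.

\subsection{Techniques of the Proof.}

If no difference of two frequencies of $\phi$ is a frequency of $V$, then $e^{it\Delta}\phi$ solves \eqref{H} exactly. We take $V=\sum_\ell V_\ell$, where the $V_\ell$ are trigonometric polynomials on increasingly sparse lattices. This produces invariant subspaces $X_0\supset X_1\supset\cdots$ such that $V_\ell$ has no effect on $X_\ell$. At stage $\ell$, the solution converges exponentially to $X_\ell$ and leaves behind a Fourier coefficient that is large in $H^s$. The scheme of successive transfers, each controlled on a half-line and each leaving a permanent coefficient, also underlies \cite{Ch}. Our invariant subspaces and transfer mechanism are different.

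A single stage is governed by the sextic term of the averaged Hamiltonian. For even solutions, the larger quartic term can be cancelled on the relevant modes by a choice of signs in $\widehat V_\ell$. One six-wave resonance makes a mode $m$ decay exponentially. While this mode is present, $L$ further resonances couple frequencies $N_0<\cdots<N_L$ in a chain, with the energy supplied by modes at lower frequencies. We tune the couplings to those of the perfect state transfer chain of \cite{CDEL}, so that a small amount of mass travels from $N_0$ to $N_L$.

The amplitude that we can transport is smaller than the other amplitudes by a fixed power of $L$, whereas the gain in frequency is worth about $L^{s/4}$ in $H^s$. This is why $s$ must be large. All the parameters of a stage can be taken polynomial in $L$, and this gives the power law.

\medskip
\noindent\textbf{Organization of the paper:}
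Section 2 contains notation and a lemma on the spreading of frequencies. In Section 3 we state the result on a single transfer and deduce the main theorems from it. Section 4 constructs the frequencies and classifies their resonances, and Section 5 carries out the transfer. The spreading lemma and an averaging lemma are proved in Appendices A and B.

\section{Some notation.}

We use the measure $dx/2\pi$ on $S^1$, so that $\widehat{V*f}=\widehat V\widehat f$ and $\|f\|_2^2=\sum|\widehat f(n)|^2$. The \emph{spectrum} $\spec f$ is the support of $\widehat f$, and $P_{>M}$ is the projection onto $|n|>M$. We fix $s$ and set
\[
[V]:=\sum_k\langle k\rangle^{\lceil4s\rceil}|\widehat V(k)|.
\]
Implicit constants may depend on $s$. All solutions constructed below are even in $x$.

The nonlinearity in \eqref{H} is a bounded cubic map on $L^2$. Hence $L^2$ solutions are global, conserve mass, and depend continuously on $(\Phi,V)\in L^2\times L^\infty$, locally uniformly in time. Adding a constant to $V$ multiplies solutions by a time-dependent phase. In particular, $H^s$ regularity persists, by \eqref{upper}. If $\spec V\subset q\Z$ and $E$ is a union of cosets of $q\Z$, then the flow preserves the condition $\spec u\subset E$. We will often use that
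\begin{equation}\label{four}
n_1+n_3=n_2+n_4,\quad n_1^2+n_3^2=n_2^2+n_4^2\quad\Longrightarrow\quad\{n_1,n_3\}=\{n_2,n_4\}.
\end{equation}

\subsection{An observation about the spreading of frequencies.}

\begin{lemma}\label{speed}
Let $[V]\le1$, and let $u$ solve \eqref{H} with $\|u\|_2\le2$. If $M\ge1$ and $|t-t'|\le M$, then
\[
\|P_{>2M}u(t)\|_2\lesssim\|P_{>M}u(t')\|_2+\Big(\frac{1+|t-t'|}{M}\Big)^{4s}.
\]
\end{lemma}

The proof is in Appendix A.

\section{Construction of the growing solutions.}

\subsection{A single transfer.}

In the following statement, $\psi$ is what the earlier stages leave behind, while $U$ and $\tilde u$ account for the later stages.

\begin{proposition}\label{step}
There is an absolute constant $s_0$ such that, for each $s\ge s_0$, there are $B\ge100s$ and $L_*$ with the following property. Let $L\ge L_*$ and $1\le q\le L$ be integers, let $K=L^{61}$, and let $0<\epsilon\le L^{-B}$. Let $\psi$ be even, with $\|\psi\|_2\le1$ and $S:=\spec\psi\subset\{0<|n|\le q/3\}$.

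Then there are a potential $V$ and an even function $\chi$, both with spectrum in $\{n\in q\Z:0<|n|\le K\}$, such that the following hold with $\phi:=\psi+\chi$.
\begin{enumerate}
\item[(a)] $[V]\le\epsilon^{1/2}$, and $\spec V$ contains no difference of two elements of $\spec\phi\cup\{0\}$.
\item[(b)] $\|\chi\|_2\le L^{-1}$, and $|\widehat\chi(N)|=LN^{-s}$ for some $0<N\le K$.
\item[(c)] Let $U$ be a potential with $\spec U\subset q\Z$ and $[U]\le\epsilon^B$. Let $\tilde u$ be an even solution for the potential $V+U$, with spectrum in $(S\cup\{0\})+q\Z$, such that
\[
\|\tilde u(t)-e^{it\Delta}\phi\|_2\le\epsilon^B\quad(t\ge0).
\]
Then there is an even solution $u$ for the same potential, with spectrum in the same set, such that
\begin{gather}
\|u(t)-\tilde u(t)\|_2\le L^{-1}e^{-\epsilon^3t}\quad(t\ge0),\label{decay}\\
\sum_{n\notin S}\min(\langle n\rangle,\epsilon^{-8})^{2s}\,|\widehat{u(0)}(n)|^2\le L^{-2}.\label{initial}
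\end{gather}
\end{enumerate}
\end{proposition}

We first show how this implies the main results. Its proof occupies Sections 4 and 5.

\subsection{Iteration of the transfer.}

\begin{proposition}\label{iterate}
Let $q_1\ge1$ be an integer and let $L_1\ge q_1$ be a sufficiently large integer. Suppose that $0<\epsilon_\ell\le L_\ell^{-B}$ and $L_{\ell+1}=\lceil\epsilon_\ell^{-B-1}\rceil$ for $\ell\ge1$. Put $K_\ell=L_\ell^{61}$ and $T_\ell=\epsilon_\ell^{-4}$.

Then there are potentials $V_\ell$, with $\spec V_\ell\subset[-K_\ell,K_\ell]$ and $[V_\ell]\le\epsilon_\ell^{1/2}$, and a solution $u$ for the potential $\sum_{\ell\ge1} V_\ell$, with spectrum in $q_1\Z$, such that
\begin{equation}\label{growth}
\|u(0)\|_{H^s}\lesssim L_1^{-1},\qquad\|u(t)\|_{H^s}\ge L_\ell/2\quad(t\ge T_\ell,\ \ell\ge1).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The invariant subspaces.} Set $\phi_0=0$. Given $\phi_{\ell-1}$ and $q_\ell$, apply Proposition \ref{step} with parameters $L_\ell,q_\ell,\epsilon_\ell$ and with $\psi=\phi_{\ell-1}$. This gives $V_\ell$ and $\chi_\ell$. Put $\phi_\ell=\phi_{\ell-1}+\chi_\ell$, and let $q_{\ell+1}$ be a multiple of $q_\ell$ in $(3K_\ell,4K_\ell]$. The hypotheses of the proposition then hold at the next stage.

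Let $X_\ell$ consist of the even $L^2$ functions with spectrum in
\[
(\spec\phi_\ell\cup\{0\})+q_{\ell+1}\Z.
\]
Then $X_\ell\subset X_{\ell-1}$. By (a), and since $q_{\ell+1}>3K_\ell$, we have $V_\ell*|f|^2=0$ for $f\in X_\ell$. Thus all of $V_1,\dots,V_\ell$ have no effect on $X_\ell$. From now on, a solution means a solution for the potential $\sum_{l\ge1}V_l$.

\smallskip
\textbf{Step 2: Finitely many transfers.} Fix $\ell_*$. By (a), $u_{\ell_*+1}:=e^{it\Delta}\phi_{\ell_*}$ is a solution. For $\ell=\ell_*,\dots,1$ we construct solutions $u_\ell$, with values in $X_{\ell-1}$, such that
\begin{equation}\label{close}
\|u_\ell(t)-e^{it\Delta}\phi_{\ell-1}\|_2\le4/L_\ell\quad(t\ge0).
\end{equation}
Given $u_{\ell+1}$, apply (c) with $\tilde u=u_{\ell+1}$ and $U=\sum_{l>\ell}V_l$. This is allowed because $4/L_{\ell+1}\le\epsilon_\ell^B$ and $[U]\le\epsilon_\ell^B$. The resulting $u_\ell$ is a solution by Step 1, and \eqref{close} follows from (b) and \eqref{decay}. Summing \eqref{decay}, we also get
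\begin{equation}\label{telescope}
\|u_1(t)-u_{\ell+1}(t)\|_2\le e^{-\epsilon_\ell^3t}\quad(t\ge0,\ 1\le\ell\le\ell_*).
\end{equation}

\smallskip
\textbf{Step 3: The initial data.} Let $M_\ell=\epsilon_\ell^{-8}$. Take a dyadic $M\in[M_\ell,M_{\ell+1})$ with $\ell<\ell_*$, or a dyadic $M\ge M_{\ell}$ with $\ell=\ell_*$. At time $t=M^{1/2}$, the right side of \eqref{telescope} is at most $\exp(-M^{1/8})$. Apply Lemma \ref{speed} to $u_1$ and to $u_{\ell+1}$, between the times $0$ and $t$. We obtain
\[
\|P_{>4M}u_1(0)\|_2\lesssim\|P_{>M}u_{\ell+1}(0)\|_2+M^{-2s}.
\]
Since $M>K_\ell$, the first term on the right vanishes if $\ell=\ell_*$. Otherwise \eqref{initial} gives
\[
\sum_{M_\ell\le M<M_{\ell+1}}M^{2s}\|P_{>M}u_{\ell+1}(0)\|_2^2\lesssim L_{\ell+1}^{-2}.
\]
The frequencies $|n|\le8M_1$ of $u_1(0)$ are controlled directly by \eqref{initial}, in which $S=\emptyset$ at the first stage. Hence $\|u_1(0)\|_{H^s}\lesssim L_1^{-1}$, uniformly in $\ell_*$.

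\smallskip
\textbf{Step 4: The limit.} Along a subsequence $\ell_*\to\infty$, the data $u_1(0)$ converge in $L^2$, and their limit obeys the same $H^s$ bound. By \eqref{close} and \eqref{telescope}, the limiting solution satisfies
\begin{equation}\label{asymptotic}
\|u(t)-e^{it\Delta}\phi_\ell\|_2\le e^{-\epsilon_\ell^3t}+\epsilon_\ell^B\quad(t\ge0,\ \ell\ge1).
\end{equation}
For $t\ge T_\ell$ the right side is at most $\epsilon_\ell\le K_\ell^{-s}/2$. At the frequency $N$ given by (b) for $\chi_\ell$, we conclude that $|\widehat{u(t)}(N)|\ge L_\ell N^{-s}/2$.
\end{proof}

\subsection{Proofs of the main results.}

By approximation, we may assume that $V_0$ is a trigonometric polynomial, strictly positive if the original potential was nonnegative. Choose $q_1$ larger than its degree. On functions with spectrum in $q_1\Z$, the potential $V_0$ acts as a constant. Up to a phase, the solution in Proposition \ref{iterate} therefore solves \eqref{H} with $V=V_0+\sum_{\ell\ge1}V_\ell$. It remains to choose the $\epsilon_\ell$ and then take $L_1$ large.

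If $\epsilon_\ell=L_\ell^{-B_\ell}$ with $B\le B_1\le B_2\le\cdots$, then
\begin{equation}\label{choice}
\|V_\ell\|_{C^r}\lesssim_r L_\ell^{61r-B_\ell/2},\qquad T_{\ell+1}\le L_\ell^{4(B+2)B_{\ell+1}^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Take all $B_\ell$ equal to $\max(B,122r+2)$. Then $\|V-V_0\|_{C^r}\lesssim L_1^{-1}$. Let $c^{-1}=8(B+2)B_1^2$. For $t\in[T_\ell,T_{\ell+1}]$, \eqref{choice} and \eqref{growth} give $t^c\le L_\ell^{1/2}<\|u(t)\|_{H^s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Let $\omega(T)=\sup_{t\ge T}\log^+G(t)/\log t$, which decreases to $0$. Choose $B_1\ge B$ large, according to the given neighborhood. Set $B_{\ell+1}=B_\ell+1$ if
\[
8(B+2)(B_\ell+1)^2\omega(T_\ell)\le1,
\]
and $B_{\ell+1}=B_\ell$ otherwise. Then $B_\ell\to\infty$, so $V\in C^\infty$ by \eqref{choice}. From the first increase onwards, $8(B+2)B_{\ell+1}^2\omega(T_\ell)\le1$. Hence $G\le L_\ell^{1/2}$ on $[T_\ell,T_{\ell+1}]$, and \eqref{growth} applies.

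(ii) Take $\epsilon_\ell=\exp(-K_\ell^2)$. Then $|V_\ell|\le\exp(RK_\ell-K_\ell^2/2)$ on $|\operatorname{Im}x|\le R$, for every $R$. The claims follow from \eqref{growth}, since $\log T_\ell=4L_\ell^{122}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
For fixed $\Phi$ and $t$, the norm $\|u(t)\|_{H^s}$ is lower semicontinuous in $V\in L^\infty$. So the potentials having the stated property for $\delta=1/n$ form an open set. It is dense by Theorem \ref{T1} or Theorem \ref{T2}(i). Intersect these sets over $n$.
\end{proof}

\begin{remark}
By \eqref{asymptotic}, the solution in Proposition \ref{iterate} is asymptotic in $L^2$ to the free solution with data $\sum\chi_\ell$, which does not belong to $H^s$. Functions of one variable give growing solutions of Hartree equations on every torus $\mathbb T^d$.
\end{remark}

\section{The resonant structure.}

Throughout this section $L,q,S,K$ are as in Proposition \ref{step}.

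\subsection{The averaged Hamiltonian.}

Let $v=(v_k)$ be a real, even, finitely supported sequence with $v_0=0$. In the interaction representation, the Hartree nonlinearity with $\widehat V=v$ is
\[
F(t,a)=\sum_{\Omega\in\Z}e^{-i\Omega t}F_\Omega(a),\qquad
F_\Omega(a)_n=\sum_{\substack{n_1-n_2+n_3=n\\2(n_1-n_2)(n_2-n_3)=\Omega}}v_{n_1-n_2}a_{n_1}\bar a_{n_2}a_{n_3}.
\]
Writing $I_n=|a_n|^2$, its mean is
\begin{equation}\label{F0}
F_0(a)_n=a_n\sum_{n'}v_{n-n'}I_{n'}.
\end{equation}
The next order of averaging produces the real Hamiltonian
\begin{equation}\label{Z}
Z(a):=\sum_{\Omega\ne0}\frac{\|F_\Omega(a)\|_2^2}{\Omega}
=\sum\frac{v_{n_1-n_2}v_{n_3-n_4}}{2(n_1-n_2)(n_2-n_5)}\,a_{n_1}\bar a_{n_2}a_{n_3}\bar a_{n_4}a_{n_5}\bar a_{n_6}.
\end{equation}
The last sum is over the sextuples with $n_1-n_2,\,n_3-n_4\in\operatorname{supp}v$, with $n_2\ne n_5$, and with
\begin{equation}\label{res}
n_1+n_3+n_5=n_2+n_4+n_6,\qquad n_1^2+n_3^2+n_5^2=n_2^2+n_4^2+n_6^2.
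\end{equation}
We call $\{n_1,n_2\}$ and $\{n_3,n_4\}$ the \emph{potential pairs} of such a term, and $\{n_5,n_6\}$ its \emph{free pair}.

\subsection{Choice of the frequencies.}

For the moment, let $m,d,\kappa,N_0$ be independent variables. Put $g=2m+\kappa$ and $N_j=N_0+j\kappa$, and define
\begin{align*}
b_0&=\frac{m^2+d^2}{2d},&c_0&=b_0-2d,\\
b_j&=\frac{N_j^2-N_{j-1}^2}{2g}+\frac g2,&c_j&=b_j-g\qquad(1\le j\le L).
\end{align*}
These definitions are made so that
\begin{equation}\label{energies}
b_0^2-c_0^2=2(m^2-d^2),\qquad b_j^2-c_j^2=N_j^2-N_{j-1}^2\quad(j\ge1).
\end{equation}
Let
\[
\mathcal P=\{d,N_0,\dots,N_L\},\qquad D=\{\pm m\pm p:p\in\mathcal P\}.
\]
The \emph{active} frequencies are the elements of
\[
\mathcal A=S\cup\{\pm m,\pm d\}\cup\{\pm N_j,\pm b_j,\pm c_j:0\le j\le L\},
\]
where the elements of $S$ are regarded as constants. Let $\mathcal E$ be the set of sums of one element of $\mathcal A\cup\{0\}$ and at most two elements of $D$.

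\begin{lemma}\label{generic}
For large $L$, one can assign values to $m,d,\kappa,N_0$ so that:
\begin{enumerate}
\item[(i)] the elements of $\mathcal A\setminus S$ lie in $q\Z$, and those of $\mathcal E$ lie in $[-K,K]$;
\item[(ii)] $\kappa\ge q$, $\ m\sim d\sim\kappa L^{1/2}$, $\ N_0\sim\kappa L^{3/4}$, $\ N_L\sim\kappa L$, and $|b_j|,|c_j|\lesssim\kappa L^{1/2}$;
\item[(iii)] a relation $\sum_{l=1}^6\pm n_l=0$ or $\sum_{l=1}^6\pm n_l^2=0$, with $n_l\in\mathcal E$, holds for these values only if it holds identically.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute
\[
(m,d,\kappa,N_0)=2qd'(2m'+\kappa')\cdot(m',d',\kappa',N').
\]
Every element of $\mathcal A\setminus S$ becomes $q$ times a cubic polynomial with integer coefficients. The image of the substitution contains an open set, so nontrivial relations remain nontrivial. There are $O(L^{18})$ relations, each of degree at most $6$. The product of the nontrivial ones thus has degree less than $H:=L^{19}$. It cannot vanish on a product of four sets with at least $H$ elements each. So it is nonzero at an integer point with
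\[
\kappa'\in[H,2H],\qquad m',d'\in[HL^{1/2},2HL^{1/2}],\qquad N'\in[HL^{3/4},2HL^{3/4}].
\]
This gives (ii) and (iii). The elements of $\mathcal E$ are $O(qH^3L^2)=O(L^{60})$.
\end{proof}

We fix these values. By (iii), we may compute with elements of $\mathcal E$ as rational functions. A \emph{form} will mean a homogeneous linear polynomial in $m,d,\kappa,N_0$. Let $\mathcal Q$ be the span of $m^2,d^2,N_0^2,\dots,N_L^2$. We record three facts.

\begin{enumerate}
\item[(F1)] Suppose $n,n'\in\mathcal A\cup\{0\}$ and $n-n'$ is a form. Then $n=n'$, or both belong to $\{0,\pm m\}\cup\pm\mathcal P$, or $\{n,n'\}=\pm\{b_j,c_j\}$ for some $j$. To see this, compare constant terms and poles along $d=0$ and $g=0$. By \eqref{energies}, $n^2-n'^2\in\mathcal Q$ in every case.
\item[(F2)] If moreover $n-n'\in D$, then one of $n,n'$ is $\pm m$ and the other lies in $\pm\mathcal P$.
\item[(F3)] If $n$ is a form and $n^2\in\mathcal Q$, then $n$ involves only one of the three groups of variables $\{m\}$, $\{d\}$, $\{\kappa,N_0\}$. Indeed, elements of $\mathcal Q$ have no cross terms between the groups.
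\end{enumerate}

\subsection{Classification of the resonances.}

\begin{lemma}\label{classify}
Let $\operatorname{supp}v=D$, and consider a term of \eqref{Z}.
\begin{enumerate}
\item[(a)] If at least five of its frequencies are active, then all six are. On even sequences its monomial is, up to conjugation, one of
\[
I_mI_pI_n\ \ (p\in\mathcal P,\ n\in\mathcal A),\qquad
a_m^2\bar a_d^2a_{c_0}\bar a_{b_0},\qquad
I_ma_{N_{j-1}}\bar a_{N_j}a_{b_j}\bar a_{c_j}\ \ (j\ge1).
\]
\item[(b)] Suppose exactly two frequencies are inactive, and their indices have the same parity. Then no frequency belongs to $S$. If no frequency is of the form $\pm N_j$, then $n_1-n_2,\,n_3-n_4\in\{\pm m\pm d\}$, and either some frequency is $\pm m$ or two of them are $\pm b_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts, each of the three pairs contains an active frequency. The difference within a pair is a sum of at most two elements of $D$. So all six frequencies lie in $\mathcal E$, and \eqref{res} holds identically.

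\smallskip
(a) Let $\{n,n'\}$ be the pair that contains the inactive frequency $n$. If all the frequencies are active, take the free pair. Put $\eta=n-n'$. By (F1) and \eqref{res},
\begin{equation}\label{inQ}
n^2-n'^2=2n'\eta+\eta^2\in\mathcal Q.
\end{equation}
If $\eta=0$, the pair is the free pair, and \eqref{four} and (F2) give a monomial of the first kind. Assume that $\eta\ne0$. Then $n'\notin S$, by homogeneity.

Suppose that $\{n,n'\}$ is a potential pair, so that $n$ is inactive and $\eta\in D$. Since $\eta$ is not a multiple of $d$ or $g$, \eqref{inQ} shows that $n'$ has no pole. Thus $n=n'\pm m\pm p$ is a form with $n^2\in\mathcal Q$. By (F3), $n=\pm p$ if $n'=\pm m$, and $n=\pm m$ if $n'\in\pm\mathcal P$. This is a contradiction.

So $\{n,n'\}$ is the free pair. By (F2), there are $p,p'\in\mathcal P$ with
\begin{equation}\label{free}
\eta\in\{\pm p\pm p',\ \pm p\pm p'\pm2m\},\qquad n^2-n'^2=\pm(p^2-m^2)\pm(p'^2-m^2).
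\end{equation}

\textbf{Case 1:} $n'\in\pm\{b_0,c_0\}$. By \eqref{inQ}, $\eta$ is a multiple of $d$. Hence $p=p'=d$ and $\eta=\pm2d$. As $n'\ne\pm d$, we have $n^2\ne n'^2$, so $n^2-n'^2=\pm(b_0^2-c_0^2)$. Since also $n-n'=\pm(b_0-c_0)$, we get $\{n,n'\}=\pm\{b_0,c_0\}$. By \eqref{res}, the monomial is of the second kind.

\textbf{Case 2:} $n'\in\pm\{b_l,c_l\}$ with $l\ge1$. Now $\eta$ is a multiple of $g$. Hence $\eta=\pm g$ and $\{p,p'\}=\{N_{j-1},N_j\}$ for some $j$. The expression $2n'\eta+\eta^2$ has no $N_0^2$ term. Thus \eqref{free} gives $n^2-n'^2=\pm(b_j^2-c_j^2)$, and $\{n,n'\}=\pm\{b_j,c_j\}$. The monomial is of the third kind.

\textbf{Case 3:} $n'$ is a form. By (F3), each of the six frequencies belongs to one of the three groups, where we assign $0$ to the group of $m$. Both relations in \eqref{res} hold in each group separately. Compare the coefficients of $m^2$, $d^2$ and $N_0^2$. Each group not containing $n$ has equally many odd and even indices, and therefore so does the group containing $n$. If that group is $\{m\}$ or $\{d\}$, the same comparison gives $n=\pm m$ or $n=\pm d$. The group $\{\kappa,N_0\}$ contains at most four frequencies, since two of the six are $\pm m$. By \eqref{four}, its frequencies agree in pairs. So $n$ is active, and the monomial is of the first kind.

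\smallskip
(b) By symmetry, we may assume that the inactive frequencies have odd indices. Write them as $n+\eta$ and $n'+\eta'$, where $n,n'$ are their active partners and $\eta,\eta'$ are nonzero forms. Let $(\nu,\nu')$ be the remaining pair, with $\nu$ of odd index. Then
\begin{equation}\label{pair}
\eta+\eta'=\nu'-\nu,\qquad2n\eta+2n'\eta'+\eta^2+\eta'^2=\nu'^2-\nu^2.
\end{equation}
We have $\nu\ne\nu'$, for otherwise \eqref{four} would make all the frequencies active. By (F1), it follows that $\nu,\nu'\notin S$.

Suppose that $n\in S$. The part of degree one in \eqref{pair} shows that $n'\in S$ and that $\eta'$ is proportional to $\eta$. The part of degree two gives $\nu'^2-\nu^2=\eta^2+\eta'^2\ne0$. So $\nu'-\nu$ and $\nu'+\nu$ are both proportional to $\eta$. But proportional active forms agree up to sign, which contradicts $\nu'^2\ne\nu^2$. The same applies to $n'$. Hence no frequency lies in $S$.

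Assume now that no $\pm N_j$ occurs. By Lemma \ref{generic}(ii) and the second relation in \eqref{res}, all six frequencies are $O(\kappa L^{1/2})$. So $n_1-n_2$ and $n_3-n_4$ lie in $\{\pm m\pm d\}$.

Assume also that $\pm m$ does not occur. By (F2), $(\nu,\nu')$ is the free pair, and by (F1), $\nu'-\nu=\pm2d$. After a reflection and a relabeling, $\eta=d+m$ and $\eta'=d-m$. Then \eqref{pair} becomes
\[
2n(d+m)+2n'(d-m)+2d^2+2m^2\in\{0,\pm2(m^2-d^2)\}.
\]
If $n$ or $n'$ had a pole along $g=0$, the terms containing $N_0$ could not cancel. So $n,n'\in\pm\{d,b_0,c_0\}$, and these are even functions of $m$. The part that is odd in $m$ gives $n=n'$, and then $n\in\{-b_0,-d,-m^2/d\}$. The last value is not active, and $n=-d$ would make $n+\eta=m$ active. Thus $n=n'=-b_0$.
\end{proof}

\subsection{The Hamiltonian on the active modes.}

Let $0<\mu<1$, and define the even sequence $v$ on $D$ by
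\begin{equation}\label{v}
v_{m-d}=-v_{m+d}=1,\qquad v_{m-N_j}=-v_{m+N_j}=\mu^{-1}.
\end{equation}
Let $v'$ be the even sequence supported on $\{\pm(m+p):p\in\mathcal P\}$ with $v'_{m+p}=\alpha_p$, where the real numbers $\alpha_p$ will be chosen below. We write $F'$ and $F_0'$ for the corresponding nonlinearity and its mean.

Let $a$ be even and supported in $\mathcal A$. By \eqref{F0}, (F2) and the signs in \eqref{v},
\begin{equation}\label{cancel}
F_0(a)=0.
\end{equation}
Take as coordinates one $a_n$ from each pair $\pm n\in\mathcal A$. By Lemma \ref{classify}(a), the vector field $F_0'+\partial_{\bar a}Z$ is tangent to this space. In these coordinates it equals $\partial_{\bar a}h$, where
\begin{equation}\label{h}
\begin{split}
h={}&I_m\sum_{p\in\mathcal P}I_p\Big(\alpha_p+\sum_nC_{pn}I_n\Big)-2\gamma_0\re\big(a_m^2\bar a_d^2a_{c_0}\bar a_{b_0}\big)\\
&+2\mu^{-2}I_m\sum_{j=1}^L\gamma_j\re\big(a_{N_{j-1}}\bar a_{N_j}a_{b_j}\bar a_{c_j}\big).
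\end{split}
\end{equation}
Here $Z$ contributes one half of its restriction to even sequences. The coefficients $C_{pn}$ are real. We assign the monomial $I_mI_dI_{N_j}$ to $p=N_j$. Since each monomial arises from boundedly many terms,
\begin{equation}\label{Cbounds}
C_{dN_j}=0,\qquad|C_{dn}|\lesssim1,\qquad|C_{N_jn}|\lesssim\mu^{-2}.
\end{equation}

We compute the remaining coefficients from \eqref{Z}. Up to reflection and the exchange of the two potential pairs, the second and third monomials arise only from
\[
(n_1,\dots,n_6)=(m,-d,-m,-d,c_0,b_0)\quad\text{and}\quad(N_{j-1},m,-m,N_j,b_j,c_j).
\]
Using $d+c_0=(m^2-d^2)/2d$, we find
\begin{gather*}
\gamma_0=\frac{2d^2}{(m^2-d^2)^2},\\
\gamma_j=\frac1{2(N_{j-1}-m)(b_j-m)}+\frac1{2(N_j+m)(N_j-b_j)}\quad(j\ge1).
\end{gather*}
By Lemma \ref{generic}(ii), the second fraction in $\gamma_j$ is $O(L^{-1/4})$ times the first. Consequently,
\begin{equation}\label{gamma}
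K^{-4}\le\gamma_0\le2,\qquad K^{-2}\lesssim|\gamma_j|\le1\quad(j\ge1).
\end{equation}

\section{Proof of Proposition \ref{step}.}

The parameters are chosen in the following order.
\begin{itemize}
\item The letter $\Theta$ denotes a power $L^C$. The exponent is absolute, does not depend on $\mu$, and may change from line to line.
\item We take $\mu=L^{-C_1}$, with $C_1$ so large that $\Theta\mu^{1/2}\le L^{-2}$ for each of the finitely many $\Theta$ below. We put $s_0=15C_1+20$.
\item The letter $\Lambda$ denotes a power $L^{C(s)}$, which may also change from line to line. We take $B\ge100s$ so large that $\Lambda\epsilon^{1/8}\le1$ for each such $\Lambda$.
\item Finally, $L_*$ is large enough to absorb the implicit constants.
\end{itemize}

\subsection{Definition of $V$ and $\chi$.}

Set
\[
\zeta=K^{-5},\qquad\sigma=2\gamma_0\zeta,\qquad\varrho=L\mu^{-3}N_L^{-s}.
\]
By \eqref{gamma}, $\sigma^{-1}\le\Theta$ and $\zeta^2\le\sigma/K$. Since $N_0/N_L\le L^{-1/5}$ and $s\ge s_0$, we have
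\begin{equation}\label{rho}
\varrho N_0^s\le L^{-3},\qquad\varrho^{-1}\le\Lambda.
\end{equation}

Let $J$ be the real symmetric matrix on $\mathbb C^{L+1}$, with basis $\mathbf e_0,\dots,\mathbf e_L$, whose only nonzero entries are
\[
J_{j-1,j}=J_{j,j-1}=\tfrac12\sqrt{j(L+1-j)}.
\]
It represents $\frac12(X\partial_Y+Y\partial_X)$ in the basis $X^jY^{L-j}/\sqrt{j!(L-j)!}$. Hence $e^{i\pi J}$ acts by the substitution $(X,Y)\mapsto(iY,iX)$, and, as in \cite{CDEL},
\begin{equation}\label{spin}
\|J\|=L/2,\qquad e^{i\pi J}\mathbf e_L=i^L\mathbf e_0.
\end{equation}

Define an even sequence $a^\infty$ by $a_n^\infty=\varrho^{-1}\widehat\psi(n)$ for $n\in S$, and by
\begin{gather*}
a^\infty_d=1,\qquad a^\infty_{N_L}=\mu^3,\qquad a^\infty_{c_j}=1\quad(j\ge0),\\
a^\infty_{b_0}=i\zeta,\qquad a^\infty_{b_j}=2\pi\sigma J_{j-1,j}/\gamma_j\quad(j\ge1).
\end{gather*}
All other entries, including $a_m^\infty$, are zero. By \eqref{gamma}, $|a^\infty_n|\le1$ for $n\notin S$. Write $I_n^\infty=|a_n^\infty|^2$ and choose
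\[
\alpha_p=-\sum_nC_{pn}I_n^\infty=O(\Lambda).
\]
The bracket in \eqref{h} then equals $\sum_nC_{pn}(I_n-I_n^\infty)$. Finally, set
\[
\widehat\phi=\varrho\,a^\infty,\qquad\chi=\phi-\psi,\qquad\widehat V=\varrho^{-2}(\epsilon v+\epsilon^2v').
\]
We have $[V]\le\Lambda\epsilon$ and $\pm m\notin\spec\phi$, so (a) follows from (F2). Part (b) holds with $N=N_L$, by \eqref{rho}. It remains to prove (c).

\subsection{An averaging lemma.}

We use the norm
\[
\|a\|^2=\sum_n\varpi(n)^2|a_n|^2,\qquad\varpi(n)=\max\big(1,K^{-3}\min(|n|,\epsilon^{-8})\big)^s.
\]
Let $u$ be an even solution for the potential $V+U$, with $\|u\|_2\le2$. Let $w(t)$ be the sequence of Fourier coefficients of
\[
\varrho^{-1}\big(\phi+e^{-it\Delta}(u(t)-\tilde u(t))\big).
\]
Subtract the equations for $u$ and $\tilde u$. In the difference of the nonlinearities, drop $U$ and replace the base point $\tilde u$ by $e^{it\Delta}\phi$. The error has $L^2$ norm $O(\epsilon^B\|u-\tilde u\|_2)$. By (a), the nonlinearity with potential $V$ vanishes at $e^{it\Delta}\phi$. Since $\varpi\le\epsilon^{-8s}$, we obtain
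\begin{equation}\label{w}
i\partial_tw=\epsilon F(t,w)+\epsilon^2F'(t,w)+R,\qquad\|R\|\le\epsilon^3\|w-a^\infty\|_2\quad(t\ge0).
\end{equation}

From now on a dot denotes the derivative in the slow time $\tau=\epsilon^2t$.

\begin{lemma}\label{average}
There are polynomial maps $Y_1,Y_2$, periodic in $t$ and preserving evenness, such that $a:=w-\epsilon Y_1(t,w)-\epsilon^2Y_2(t,w)$ satisfies
\begin{gather}
\|a-w\|\le\Lambda\epsilon\min\big(\|w-a^\infty\|,\|a-a^\infty\|\big),\label{near}\\
i\dot a=\epsilon^{-1}F_0(a)+F_0'(a)+\partial_{\bar a}Z(a)+\mathcal R,\qquad\|\mathcal R\|\le\Lambda\epsilon\|a-a^\infty\|.\label{avg}
\end{gather}
\end{lemma}

The proof is in Appendix B.

\subsection{Control of the solution backwards in time.}

Given a slow time $T>0$ and $0<\theta\le\mu$, let $u$ be the solution determined by
\begin{equation}\label{terminal}
w=a^\infty+\mu\theta(\delta_m+\delta_{-m})\quad\text{at }\tau=T.
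\end{equation}
It is even, has $\|u\|_2\le2$, and has spectrum in $(S\cup\{0\})+q\Z$. Write
\[
a_m=\mu(\lambda+i\nu)\quad(\lambda,\nu\in\mathbb R),\qquad\xi=\mu^{-3}(a_{N_0},\dots,a_{N_L}).
\]
Let $a^\perp$ be the inactive part of $a$, and let $\mathcal B=S\cup\{d\}\cup\{b_j,c_j:0\le j\le L\}$.

\begin{lemma}\label{backward}
On every interval $[\tau_0,T]\subset[0,T]$ on which $\lambda\le1$, we have $\lambda>0$, $\ \dot\lambda\le-\sigma\lambda/2$, and
\begin{equation}\label{strong}
\begin{gathered}
|\nu|\le\Theta\mu\lambda,\qquad|\xi-e^{i\pi\lambda^2J}\mathbf e_L|\le\Theta\mu\lambda,\qquad\|a^\perp\|\le\Lambda\epsilon\lambda,\\
|a_n-a_n^\infty|\le\Theta\mu^2(1+|a_n^\infty|)\lambda\quad(n\in\mathcal B),\\
|I_n-I_n^\infty|\le\Lambda\epsilon^{1/2}\lambda\quad(n\in S).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We use a continuity argument, starting from $T$, under the weaker assumptions $\lambda>0$ and
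\begin{equation}\label{weak}
\begin{gathered}
|\nu|\le\mu^{1/2}\lambda,\qquad|\xi-\mathbf e_L|\le2L\lambda,\qquad\|a^\perp\|\le\epsilon^{3/4}\lambda,\\
|a_n-a_n^\infty|\le\mu(1+|a_n^\infty|)\lambda\quad(n\in\mathcal B),\\
|I_n-I_n^\infty|\le\mu\lambda\quad(n\in S).
\end{gathered}
\end{equation}
By \eqref{spin}, the bounds \eqref{strong} imply \eqref{weak} with strict inequalities. At $\tau=T$, \eqref{near} gives $\lambda=\theta(1+O(\Lambda\epsilon))$, and all the left sides in \eqref{weak} are $O(\Lambda\epsilon\lambda)$. So it suffices to prove the conclusions on an interval $[\tau,T]$ where \eqref{weak} holds. There we have
\[
\|a-a^\infty\|\le\Lambda\lambda,\qquad|a_{N_j}|\le\Theta\mu^3,\qquad|I_n-I_n^\infty|\le\Theta\mu\quad(n\in\mathcal A).
\]

\textbf{The active modes.} By \eqref{F0}, \eqref{cancel} and Lemma \ref{classify}(a), the inactive modes enter the active components of \eqref{avg} at least quadratically, apart from $\mathcal R$. Their contribution is $O(\Lambda\epsilon^{-1}\|a^\perp\|^2)$. Thus
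\[
i\dot a_n=\partial_{\bar a_n}h+O(\Lambda\epsilon^{1/2}\lambda)\quad(n\in\mathcal A).
\]

Take first $n=m$. By \eqref{Cbounds}, the first and third terms of \eqref{h} contribute $O(\Theta\mu|a_m|)$. The second contributes $-2\gamma_0(i\zeta+O(\mu))\bar a_m$. Therefore
\[
\dot\lambda=-\sigma\lambda+O(\Theta\mu\lambda),\qquad\dot\nu=\sigma\nu+O(\Theta\mu\lambda).
\]
It follows that $\dot\lambda\le-\sigma\lambda/2$. In particular, $\lambda$ stays positive backwards in time, and
\begin{equation}\label{integral}
\int_\tau^T\lambda\le2\sigma^{-1}\lambda(\tau)\le\Theta\lambda(\tau).
\end{equation}
Integrating the equation for $\nu$ backwards from $T$ gives the bound on $\nu$.

Next let $n\in\mathcal B$. Every term of $h$ is at least quadratic in $a_m$, and every factor $\mu^{-2}$ is accompanied by two factors $a_{N_j}$. Hence
\[
|\partial_{\bar a_n}h|\le\Theta\mu^2(1+|a_n^\infty|)\lambda^2.
\]
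For $n\in S$, the quantity $\partial_{\bar a_n}h$ is a real multiple of $a_n$, so $|\dot I_n|\le\Lambda\epsilon^{1/2}\lambda$. By \eqref{integral}, the last two bounds in \eqref{strong} follow.

For $n=N_j$, the first term of \eqref{h} contributes $O(\Theta\mu\lambda^2|a_{N_j}|)$, by \eqref{Cbounds}. In the third term we have
\[
\mu^{-2}I_m=\lambda^2(1+O(\mu)),\qquad\gamma_ja_{b_j}\bar a_{c_j}=2\pi\sigma J_{j-1,j}+O(\mu).
\]
Therefore
\[
i\dot\xi=2\pi\sigma\lambda^2J\xi+O(\Theta\mu\lambda).
\]
Combining this with the equation for $\lambda$, we get
\[
\frac d{d\tau}\big(e^{-i\pi\lambda^2J}\xi\big)=O(\Theta\mu\lambda).
\]
At $\tau=T$ we have $\lambda\le2\mu$, so the vector in parentheses is $\mathbf e_L+O(\Theta\mu\lambda(T))$. The bound on $\xi$ follows from \eqref{integral}.

\smallskip
\textbf{The inactive modes.} The fields $F_0$ and $F_0'$ multiply each coordinate by a real number, so they do not change $\|a^\perp\|$. Expand $Z$ in powers of $a^\perp$. There is no linear part, by Lemma \ref{classify}(a). The parts of order at least three contribute $O(\Lambda\|a^\perp\|^2)$ to $\dot a^\perp$.

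The quadratic terms containing $a^\perp_n\overline{a^\perp_{n'}}$ form a Hermitian form. If $n\ne n'$ in such a term, then \eqref{res} gives $|n-n'|\le4K$ and $|n+n'|\le2K^2$. Thus $\varpi(n)=\varpi(n')=1$. The associated operator commutes with $\varpi$, and so it does not change $\|a^\perp\|$ either.

The other quadratic terms are those of Lemma \ref{classify}(b). There are at most $\Theta$ of them, and $\varpi=1$ on their frequencies. They contain no amplitude from $S$, so all their active factors are $O(1)$. We bound the coefficient of the two inactive factors as follows.
\begin{itemize}
\item If some $\pm N_j$ occurs, it is $O(\mu^{-2}\cdot\Theta\mu^3)$.
\item Otherwise the factors $v$ have modulus one. If $\pm m$ occurs, the coefficient is $O(\mu)$.
\item There remain $O(1)$ terms with two factors $a_{\pm b_0}$. Their coefficients are $O(\zeta^2)$.
\end{itemize}
Since $\Theta\mu+O(\zeta^2)\le\sigma/4$, we conclude that
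\[
\Big|\frac d{d\tau}\|a^\perp\|\Big|\le\frac\sigma4\|a^\perp\|+\Lambda\epsilon\lambda.
\]
We have $\lambda(\tau')\le e^{-\sigma(\tau'-\tau)/2}\lambda(\tau)$ for $\tau'\ge\tau$. So Gronwall's inequality, applied backwards from $T$, gives $\|a^\perp\|\le\Lambda\epsilon\lambda$.
\end{proof}

\subsection{Conclusion of the proof.}

For fixed $T$, the number $\max_{[0,T]}\lambda$ depends continuously on $\theta$ and tends to $0$ as $\theta\to0$. If $T$ is large, it exceeds $1$ at $\theta=\mu$, since otherwise Lemma \ref{backward} would give $\lambda(0)\ge\frac12\mu e^{\sigma T/2}>1$. Choose $\theta$ for which the maximum equals $1$, and call the solution $u^T$. Lemma \ref{backward} applies on all of $[0,T]$, so
\[
\lambda(0)=1,\qquad\lambda(\tau)\le e^{-\sigma\tau/2}.
\]
By \eqref{near} and \eqref{strong}, for $0\le t\le\epsilon^{-2}T$,
\begin{equation}\label{uT}
\|u^T(t)-\tilde u(t)\|_2\le2\varrho\|a-a^\infty\|\le\Theta\mu(\varrho+\|\phi\|_2)\lambda\le L^{-1}e^{-\epsilon^3t}.
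\end{equation}

We next check \eqref{initial} for $u^T$. The Fourier coefficients of $u^T(0)$ are the sum of $\varrho a(0)$, of $\varrho(w(0)-a(0))$, and of the coefficients of $\tilde u(0)-\phi$. In the norm of \eqref{initial}, the last two parts and $\varrho a^\perp(0)$ contribute at most
\[
\Lambda\epsilon+\epsilon^{B-8s}\le L^{-2}.
\]
By \eqref{spin} and \eqref{strong}, $\xi(0)=i^L\mathbf e_0+O(\Theta\mu)$. So the modes $\pm N_1,\dots,\pm N_L$ contribute
\[
O(\varrho\mu^3N_L^s\cdot\Theta\mu)=O(L\Theta\mu)=O(L^{-2}).
\]
The remaining $O(L)$ active modes outside $S$ have frequency at most $N_0$ and amplitude $O(\varrho)$. By \eqref{rho}, they contribute $O(L^{-5/2})$. This proves \eqref{initial} for $u^T$.

Finally, we let $T\to\infty$. Lemma \ref{speed} and \eqref{uT} show that, for every fixed $t\ge0$,
\[
\limsup_{M\to\infty}\ \limsup_{T\to\infty}\|P_{>2M}u^T(0)\|_2\lesssim e^{-\epsilon^3t}.
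\]
Since $t$ is arbitrary, $u^T(0)$ converges in $L^2$ along a sequence $T\to\infty$. The solution with the limiting data is even, has the required spectrum, and satisfies \eqref{decay} and \eqref{initial}. This proves Proposition \ref{step}. \qed

\begin{remark}
The construction uses the exact free solutions of \eqref{H}, and the freedom to choose $\widehat V$. It does not apply as it stands to the other two modifications of the cubic NLS in \cite{So}, which have an external potential or an inhomogeneous nonlinearity.
\end{remark}

\section{Appendix A: Proof of Lemma \ref{speed}.}

Let $l_0=\lceil4s\rceil$ and $\vartheta(n)=1+\min((|n|-M)_+,M)$. This function is $1$-Lipschitz and at least $1$. So, for $1\le l\le l_0$,
\[
|\vartheta(n+k)^l-\vartheta(n)^l|\lesssim\langle k\rangle^l\vartheta(n)^{l-1}.
\]
The function $W=V*|u|^2$ is real and satisfies $[W]\le4$. Regarding $\vartheta$ as a Fourier multiplier and commuting it with $W$, we obtain
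\[
\Big|\frac d{dt}\|\vartheta^lu\|_2\Big|\lesssim\|\vartheta^{l-1}u\|_2.
\]
Integrating $l_0$ times, and using $|t-t'|\le M$, gives
\[
\|\vartheta^{l_0}u(t)\|_2\lesssim\sum_{l=0}^{l_0}|t-t'|^{l_0-l}\|\vartheta^lu(t')\|_2\lesssim(1+|t-t'|)^{l_0}+M^{l_0}\|P_{>M}u(t')\|_2.
\]
The lemma follows, because $\vartheta(n)\ge M$ for $|n|>2M$. \qed

\section{Appendix B: Proof of Lemma \ref{average}.}

Let $\mathbb M$ denote the mean over $t\in[0,2\pi]$, and let $\mathrm d$ denote the real differential in the sequence variable. Define $Y_1$ and $Y_2$ as the periodic solutions with mean zero of
\begin{gather*}
i\partial_tY_1=F-F_0,\qquad i\partial_tY_2=\Xi-\mathbb M\,\Xi,\\
\Xi:=F'-i\,\mathrm dY_1[-iF]+\mathrm dF_0[Y_1].
\end{gather*}
Thus $Y_1=\sum_{\Omega\ne0}\Omega^{-1}e^{-i\Omega t}F_\Omega$. Both maps preserve evenness. Since $F(t,a^\infty)=F'(t,a^\infty)=0$ for all $t$, the maps $F_0,F_0',Y_1,\Xi,Y_2$ all vanish at $a^\infty$.

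The sequences $v,v'$ are supported in $[-K,K]$, and $\varpi(n+k)\lesssim\varpi(n)$ for $|k|\le K$. So the trilinear maps defining $F$ and $F'$ are bounded in $\|\cdot\|$ by $\Lambda$ times the weighted norm of one argument and the $\ell^2$ norms of the other two. Bounds of this kind, with a single weighted factor, are preserved by composition and by integration in $t$. We have $\|w\|_2\le\Lambda$ by conservation of mass, and $\|a^\infty\|\le\Lambda$. Therefore every polynomial of bounded degree that is built in this way, and that vanishes at $a^\infty$, is $O(\Lambda\|w-a^\infty\|)$. This proves \eqref{near}.

Differentiate $a=w-\epsilon Y_1-\epsilon^2Y_2$ using \eqref{w}, and expand $F_0(w)$ and $(\mathbb M\,\Xi)(w)$ around $a$. The same bounds give
\[
i\partial_ta=\epsilon F_0(a)+\epsilon^2(\mathbb M\,\Xi)(a)+O(\Lambda\epsilon^3\|a-a^\infty\|).
\]
It remains to compute $\mathbb M\,\Xi$. We have $-iF=\partial_tY_1-iF_0$ and $\mathbb MY_1=0$. An integration by parts in $t$ yields
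\[
\mathbb M\,\Xi=F_0'+\mathbb M\big(\mathrm dF[Y_1]\big)
=F_0'+\sum_{\Omega\ne0}\frac1\Omega\Big(\partial_aF_{-\Omega}\cdot F_\Omega+\partial_{\bar a}F_\Omega\cdot\overline{F_\Omega}\Big).
\]
Since $v$ is real and even, $F_\Omega=\partial_{\bar a}H_\Omega$, where the quartic polynomials $H_\Omega=\frac12\sum_nF_\Omega(a)_n\bar a_n$ satisfy $\overline{H_\Omega}=H_{-\Omega}$. By the symmetry of second derivatives, the last sum is $\partial_{\bar a}\sum_{\Omega\ne0}\Omega^{-1}\|F_\Omega\|_2^2=\partial_{\bar a}Z$. Passing to the slow time gives \eqref{avg}. \qed

\end{document}
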